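\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\FC}{\operatorname{FC}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\FCont}{\operatorname{FCont}}
\newcommand{\CFr}{\operatorname{CFr}}
\newcommand{\EmbOT}{\operatorname{Emb}^{\mathrm{OT}}}
\newcommand{\rel}{\operatorname{rel}}
\newcommand{\cod}{\operatorname{cod}}
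\newcommand{\dv}{\operatorname{div}}
\newcommand{\std}{\mathrm{std}}

\begin{document}

\title{Persistently overtwisted contact $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a complete $h$-principle, with no overtwisted disk fixed, for a class of contact $3$-manifolds that contains the strongly overtwisted ones and infinitely many overtwisted $3$-spheres. On $\NS^3$ and on connected sums of copies of $\NS^1\times\NS^2$ the result is sharp. The $h$-principle fails exactly when the Euler class vanishes and the $d_3$-invariant exceeds that of the tight structure by some $n\geq1$, and it then fails for the first time on $\pi_n$. The case $n=1$ on $\NS^3$ is due to Chekanov and Vogel. We deduce corresponding results for contactomorphism groups and for spaces of overtwisted disks.
\end{abstract}

\maketitle

\section{Introduction}

Eliashberg's $h$-principle \cite{E89} describes the families of contact structures that share a \emph{fixed} overtwisted disk. Much less is known when no disk is fixed. Taylor \cite{Taylor} showed that the inclusion of overtwisted structures into plane fields has a homotopy section. It need not be an equivalence: Chekanov and Vogel \cite{Vogel} found an essential, formally trivial loop of overtwisted structures on $\NS^3$ with $d_3=\frac12$, and showed that there is no such loop for other values of $d_3$. On the flexible side, Fern\'andez \cite{F} proved a complete $h$-principle for \emph{strongly overtwisted} manifolds, which are those containing a surface that violates the Bennequin--Eliashberg inequality. On a closed manifold this requires a non-torsion Euler class, so it excludes $\NS^3$. To our knowledge, no closed example with torsion Euler class was known to satisfy the complete $h$-principle, and no failure was known beyond $\pi_1$. This leaves the following form of \cite[Problem 31]{EN}.

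\begin{problem}\label{problem}
Decide which overtwisted contact $3$-manifolds satisfy the complete $h$-principle. For the others, find the first degree in which it fails.
\end{problem}

In this article we enlarge the class of \cite{F}, and we solve Problem \ref{problem} for $\NS^3$ and all connected sums of copies of $\NS^1\times\NS^2$.

\subsection{Main results}

All $3$-manifolds are compact, connected and oriented. Contact structures are positive and co-oriented, and plane fields are fixed near the boundary. We write $\C(M;\xi)$ and $\FC(M;\xi)$ for the components of $\xi$ in the spaces of contact structures and of plane fields, and
\[ i_{\C}:\C(M;\xi)\hookrightarrow\FC(M;\xi) \]
for the inclusion. The notation $\rel A$ means that the germ along $A$ is fixed.

\subsubsection{Persistently overtwisted contact $3$-manifolds}

Let $f:M\to\R$ be continuous and non-constant. A \emph{slab} is the preimage of an open interval. Let $\U_m$ be the open set of contact structures that have $m$ overtwisted slabs whose intervals have disjoint closures, and put $\U_\infty=\bigcap_m\U_m$.

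\begin{definition}
We call $(M,\xi)$ \emph{$k$-persistently overtwisted} if there are a function $f$ and a finite set $A$ of interior points such that, for $0\leq j\leq k$, every map $\NS^j\to\C(M;\xi,\rel A)$ is homotopic to a map into $\U_\infty$. If this holds for all $k$, we call it \emph{persistently overtwisted}.
\end{definition}

\begin{theorem}\label{thm:general}
If $(M,\xi)$ is $k$-persistently overtwisted, then $i_{\C}$ is surjective on all homotopy groups and bijective on $\pi_j$ for $j\leq k$. Every strongly overtwisted manifold is persistently overtwisted.
\end{theorem}

This contains the main theorem of \cite{F}. Its proof is soft. The real work is to find persistently overtwisted manifolds in which no surface violates the Bennequin--Eliashberg inequality.

\subsubsection{The sharp $h$-principle}

Let $M_g=\#^g(\NS^1\times\NS^2)$ for $g\geq0$, so that $M_0=\NS^3$. It has a unique tight contact structure $\xi_{\std}$ up to isotopy \cite{E92,Colin}. Plane fields with $e(\xi)=0$ are classified up to homotopy by the integer
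\[ n(\xi)=d_3(\xi)-d_3(\xi_{\std}), \]
where $d_3$ is normalized as in \cite{Gompf}. On $\NS^3$ we have $n(\xi)=d_3(\xi)+\frac12$.

\begin{theorem}\label{thm:main}
Let $\xi$ be an overtwisted contact structure on $M_g$.
\begin{itemize}
\item[(i)] If $e(\xi)\neq0$, or if $e(\xi)=0$ and $n(\xi)\leq0$, then $(M_g,\xi)$ is persistently overtwisted and $i_{\C}$ is a weak homotopy equivalence.
\item[(ii)] If $e(\xi)=0$ and $n=n(\xi)\geq1$, then $i_{\C}$ is an isomorphism on $\pi_k$ for $k<n$. On $\pi_n$ it is surjective but not injective.
\end{itemize}
\end{theorem}

\begin{remark}
The case $e(\xi)\neq0$ is in \cite{F}, and the statements about $\pi_1$ for $\NS^3$ are in \cite{Vogel}. We do not compute the kernel in (ii). Problem \ref{problem} remains open for other manifolds.
\end{remark}

\subsection{Applications}

Let $\FCont(M,\xi)$ be the group of formal contactomorphisms, $\EmbOT(M,\xi)$ the space of embeddings of the standard overtwisted disk, and $\CFr(M,\xi)$ the space of oriented frames of $\xi$, as in \cite{F}.

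\begin{corollary}\label{cor:cont}
In case (i) of Theorem \ref{thm:main}, the maps
\[ \Cont(M_g,\xi)\to\FCont(M_g,\xi),\qquad \EmbOT(M_g,\xi)\to\CFr(M_g,\xi) \]
are weak homotopy equivalences. In case (ii) they are $(n-1)$-connected but not $n$-connected.
\end{corollary}

\begin{corollary}\label{cor:sphere}
If $\xi$ is overtwisted on $\NS^3$ and $d_3(\xi)\leq-\frac12$, then $\C(\NS^3;\xi)$ is weakly equivalent to a component of $\operatorname{Maps}(\NS^3,\NS^2)$, and there is a homotopy fiber sequence
\[ \Omega^4\NS^2\to\Cont(\NS^3,\xi)\to\NS^3\times\NS^1. \]
\end{corollary}

Farias, Fern\'andez, Presas and S\'anchez-Arellano \cite[\S1.1]{FFPS} ask whether the space of overtwisted disks can be disconnected on a manifold other than $\NS^3$. It can.

\begin{corollary}\label{cor:disks}
For overtwisted $\xi$, the space $\EmbOT(M_g,\xi)$ is disconnected if and only if $e(\xi)=0$ and $n(\xi)=1$.
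\end{corollary}

\subsection{Outline}

Section \ref{sec:slabs} proves Theorem \ref{thm:general} by patching disjoint overtwisted disks, in the spirit of \cite{BEM,Taylor}. Following Giroux \cite{G00} and Vogel \cite{Vogel}, we then sweep $M_g$ out by spheres. Outside $\U_\infty$, all overtwistedness is concentrated on finitely many of them. Section \ref{sec:spheres} shows that such a sphere contributes between $1$ and $c-1$ to $n(\xi)$, where $c$ is its number of retrograde connections. Such a sphere occurs in codimension at least $c-1$, which gives the flexible statements in Section \ref{sec:generic}. In Section \ref{sec:exotic} we show that the complement of $\U_\infty$ is a mod $2$ cycle of codimension $n$, and that it detects an exotic $n$-sphere. The corollaries are proved in Section \ref{sec:applications}.

The case $c=2$ is the mechanism behind \cite{Vogel}. The moves in Section \ref{sec:spheres} are a version of Honda's bypasses \cite{Honda}. Their combinatorics is related to \cite{HKM,KM}, and our linking computation is related to Huang's computation for bypass triangles \cite{Huang}.

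\section{Families with many overtwisted slabs}\label{sec:slabs}

In this Section we collect the results that we use and prove Theorem \ref{thm:general}.

\subsection{Background}

\begin{theorem}[Eliashberg \cite{E89}]\label{thm:E}
Let $A\subseteq M$ be closed with connected complement, and let $\Delta\subseteq M\setminus A$ be a disk. Fix a contact germ along $A$ and the germ of an overtwisted disk along $\Delta$. The inclusion of contact structures with these germs into plane fields with these germs is a weak homotopy equivalence.
\end{theorem}

We call a compact set \emph{tight} if it has a tight neighborhood, and \emph{overtwisted} otherwise. By Gray stability, both the tightness of a compact set and the existence of an overtwisted disk in an open set persist under small perturbations of $\xi$.

Let $S$ be an oriented sphere in $(M,\ker\alpha)$, with area form $\omega$. Its characteristic foliation is directed by the field $X$ with $\iota_X\omega=\alpha|_S$. A singular point is positive or negative according to the sign of $\dv X$, which is never zero there. An isolated singular point is topologically a source, sink, saddle or saddle-node. A positive one has at most two incoming leaves, and a negative one has at most two outgoing leaves. A \emph{separatrix} is a leaf that bounds a hyperbolic sector. A \emph{retrograde connection} is a leaf from a negative singular point to a positive one.

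The sphere is convex if there is a \emph{dividing function}, that is, a function $u$ with
\begin{equation}\label{eq:div}
u\,\dv X-X(u)>0.
\end{equation}
The flow then crosses the dividing set $\Gamma=\{u=0\}$ from $R_+=\{u>0\}$ to $R_-=\{u<0\}$. We use the following standard facts.

\begin{itemize}
\item[(G1)] \cite{G91,G00} A sphere with finitely many singular points is convex if and only if its closed leaves are hyperbolic and it has no retrograde connection. If moreover all leaves converge to singular points, then $R_+$ retracts onto the \emph{positive graph}, formed by the positive singular points and their incoming leaves.
\item[(G2)] \cite{G91,G00,G01} A convex sphere is tight if and only if $\Gamma$ is connected. Any foliation divided by $\Gamma$ can be realized by an isotopy through convex spheres, supported near the set where the foliation changes. A ball remains tight while its boundary moves through convex spheres.
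\item[(G3)] \cite[Lemma 2.14]{G00} In a product family of spheres $S_t$, a retrograde connection between nondegenerate saddles breaks with nonzero speed, and always in the same direction.
\item[(E)] \cite{E92} A tight structure on a ball is determined up to isotopy by the boundary foliation. A transverse unknot bounding a disk in a tight manifold has self-linking number at most $-1$. If equality holds, a $C^0$-small isotopy of the disk relative to its boundary makes the foliation radial.
\item[(C)] \cite{Colin} If the complement of finitely many disjoint tight convex spheres is tight, then the whole manifold is tight.
\end{itemize}

\subsection{Patching overtwisted disks}

Fix $f$ and $A$, and work with structures that are fixed near $A\cup\partial M$.

\begin{proposition}\label{prop:patch}
Let $K=[0,1]^d$ and $m\geq1$. Every family of plane fields over $K$ whose restriction to $\partial K$ lies in $\U_\infty$ is homotopic, relative to $\partial K$, to a family in $\U_m$.
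\end{proposition}

\begin{proof}
We may assume that the family lies in $\U_\infty$ over a collar $K_0$ of $\partial K$. Choose interior points $z_1,\dots,z_m\notin A$ with distinct values of $f$. Subdivide $K$ into small cubes, and call a cube \emph{outer} if it lies in $K_0$. If the subdivision is fine enough, the remaining cubes avoid a smaller collar. Moreover, by Gray stability, each outer cube has $m3^d$ disjoint closed intervals whose slabs contain families of overtwisted disks over that cube. We can require these intervals to avoid $f(A)$ and the values $f(z_j)$.

We select $m$ intervals for each outer cube, so that cubes which meet receive disjoint intervals. Among the available intervals of the cubes that still need one, select an interval $I$ with the smallest right endpoint. Discard the intervals of those neighboring cubes that meet $I$, and repeat. A discarded interval contains the right endpoint of $I$, so each neighbor loses at most one interval per step. A cube has fewer than $3^d$ neighbors, so it never runs out.

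Choose balls around the $z_j$ that lie in disjoint slabs and miss all selected slabs. Homotope the plane fields inside these balls, relative to $\partial K$, so that each ball contains a fixed overtwisted disk over all non-outer cubes. Assign these $m$ disks to the non-outer cubes.

For a cell $\sigma$ of the subdivision, let $\Delta_\sigma$ be the union of the disks assigned to the cubes containing $\sigma$. These disks are disjoint, and $\Delta_\sigma\subseteq\Delta_\tau$ for every face $\tau$ of $\sigma$. Over $\sigma$ we can make $\Delta_\sigma$ constant by an isotopy. Now proceed by induction on the cells not contained in $\partial K$, applying Theorem \ref{thm:E} over $\sigma$ relative to $\partial\sigma$ and $\Delta_\sigma$. The result is a family of contact structures which still has the assigned disks, so it lies in $\U_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
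Choose the base point in $\U_\infty$. Proposition \ref{prop:patch} shows that $i_{\C}$ is surjective on all homotopy groups, both with and without $A$ fixed. It also shows that a formally trivial sphere in $\U_\infty$ bounds a disk of contact structures. So, relative to $A$, the inclusion is injective on $\pi_j$ for $j\leq k$.

Evaluation at $A$ gives fibrations of $\C(M;\xi)$ and $\FC(M;\xi)$ over a product of $2$-spheres. By the parametric Darboux theorem, their fibers are equivalent to the spaces relative to $A$. Hence
\begin{equation}\label{eq:relA}
\pi_j\big(\FC(M;\xi),\C(M;\xi)\big)\cong\pi_j\big(\FC(M;\xi,\rel A),\C(M;\xi,\rel A)\big),
\end{equation}
and the first claim follows.

Now let $\Sigma\times(-1,1)$ be a neighborhood of a strongly overtwisted surface, vertically invariant near $\partial\Sigma$. Put $f=|t|$ on it and $f=1$ elsewhere. Each $\Sigma\times\{t\}$ is strongly overtwisted for every structure in $\C(M;\xi)$. By the Bennequin--Eliashberg inequalities it is then overtwisted \cite[\S2]{F}. Thus $\C(M;\xi)\subseteq\U_\infty$.
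\end{proof}

\section{Spheres with tight sides}\label{sec:spheres}

In this Section $S$ is a sphere with finitely many singular points and with \emph{tight sides}: it has a neighborhood $S\times(-\epsilon,\epsilon)$ in which the complement of $S$ is tight. Let $E$ be the set of its retrograde connections and put $c=|E|$.

We will see that $S$ has arbitrarily thin neighborhoods $N$ bounded by two tight convex spheres. Capping $N$ with tight balls gives a contact sphere $\widehat N$. The \emph{charge} of $S$ is
\[ n(S)=d_3(\widehat N)+\tfrac12. \]
It does not depend on $N$, because the sides are tight. It vanishes if $S$ is tight.

\begin{theorem}\label{thm:charge}
If $S$ is overtwisted, then $1\leq n(S)\leq c-1$.
\end{theorem}

\subsection{Resolving the connections}

Near a regular point we use coordinates with $S=\{z=0\}$ and $\alpha=dy+z\,dx$. A \emph{box} is a rectangle $[0,1]\times I$ in the $(x,y)$-plane. The flow enters it at $x=0$ and exits at $x=1$. On the graph of a function $\phi$, the leaves have slope $-\phi$.

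\begin{lemma}\label{lem:converge}
Every leaf of $S$ converges to a singular point in both directions.
\end{lemma}

\begin{proof}
It is enough to show that regular points are wandering. Suppose that one is not, and center a box there. Since successive crossings of a transversal are monotone on a sphere, some leaf leaves the box and first returns to it at heights arbitrarily close to $0$. Close this leaf up by an almost horizontal arc. The resulting simple curve bounds a disk $D\subseteq S$.

Let $\phi\geq0$ be a bump function which is positive on the interior of the box. On the graph of $\phi$, the curve is everywhere tangent or positively transverse to the foliation, and it is transverse somewhere. On the graph of $-\phi$ the same holds with the opposite sign. So it can be made transverse on both graphs, with the flow leaving $D$ on one and entering $D$ on the other. The singular points in $D$ are the same in both cases, so the two self-linking numbers are opposite. The two disks can be pushed into the two tight sides, which contradicts (E).
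\end{proof}

Choose disjoint boxes $B_i=[0,1]\times I_i$, $i\in E$, in which the connection $\gamma_i$ is the line $y=0$. By Lemma \ref{lem:converge} we can take $I_i$ so short that $B_i$ meets the separatrices only in this line. We can also arrange that the $2c$ horizontal edges lie on distinct leaves. Divide $I_i$ into a \emph{middle} and two very short end intervals, the lower and upper \emph{fringes}. Let $S'$ be the complement of the interiors of the boxes. A \emph{state} is a subset $J\subseteq E$.

\begin{lemma}\label{lem:boxes}
There is a solution $u$ of \eqref{eq:div} on $S'$ which is positive on the entry fringes and exit middles, and negative on the exit fringes and entry middles, away from the points where these meet. For each state $J$ there is a convex sphere $S_J$ close to $S$ with the following properties.
\begin{itemize}
\item[(a)] It is a graph which agrees with $S$ on $S'$. It lies above $S$ over $B_i$ for $i\in J$, and below $S$ over the other boxes.
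\item[(b)] It has a dividing function extending $u$. For $i\in J$, the set $R_+$ crosses $B_i$ in one band, from the upper entry fringe to the exit middle. The set $R_-$ crosses it in one band, from the entry middle to the lower exit fringe. For $i\notin J$ the same holds with upper and lower exchanged.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A_+\subseteq S'$ be the union of the positive singular points, the entry fringes, and the leaves of $S'$ that end in either. Let $A_-$ be the union of the negative singular points, the exit fringes, and the leaves of $S'$ that start in either.

No leaf belongs to both sets. Indeed, the retrograde connections have been cut, and no separatrix meets a fringe. Moreover, leaves starting in a short exit fringe follow an edge leaf, which either enters a middle or converges to a negative singular point together with all nearby leaves.

So $A_+$ and $A_-$ are disjoint compact sets, invariant under the backward and forward flow respectively. The only recurrent points in $A_\pm$ are singular points of sign $\pm$. Giroux's construction in the proof of (G1) now applies. Thicken $A_\pm$ to regions on which $\pm\dv X>0$ for a suitable area form. The rest of $S'$ is fibered by compact leaves, and we take $\Gamma$ to be a cross-section of them. We choose it after the exit middles and before the entry middles. This gives $u$.

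Let $\psi$ be a diffeomorphism of $I_i$ which is the identity near the ends and satisfies $\psi(y)\leq y$. Interpolating linearly from the identity to $\psi$ shows that $\psi$ is the holonomy of a graph with $0\leq\phi\leq O(|I_i|)$. After straightening the leaves, \eqref{eq:div} says that a positive rescaling of $u$ decreases along them. So $u$ extends over this graph if and only if
\[ u(1,\psi(y))<\psi'(y)\,u(0,y)\qquad\text{for all }y\in I_i. \]
This holds if $\psi$ stretches a tiny interval of the upper fringe over the middle, and compresses the middle into a tiny interval of the lower fringe. The extension has the signs stated in (b). For $i\notin J$ use the mirror image.
\end{proof}

We call a state \emph{tight} if $S_J$ is tight. The spheres $S_\emptyset$ and $S_E$ can be pushed into the two sides of $S$, so $\emptyset$ and $E$ are tight. Their push-offs bound a neighborhood $N$ as above.

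The components of $\{u>0\}$ in $S'$ are the \emph{positive regions}, and negative regions are defined in the same way. Since $S_\emptyset$ is tight, there are $c+1$ regions of each sign and they are all disks. Let $o_i$, $a_i$ and $b_i$ be the positive regions that contain the exit middle, the lower entry fringe and the upper entry fringe of $B_i$. Let $G_J$ be the graph on the positive regions with edges $o_ib_i$ for $i\in J$ and $o_ia_i$ for $i\notin J$. It is homotopy equivalent to $R_+\subseteq S_J$, so $J$ is tight if and only if $G_J$ is a tree.

Work over $\Z_2$. The vectors $o_i+a_i$ form a basis of the space of even $0$-chains. Let $P$ be the matrix that expresses the vectors $o_i+b_i$ in this basis. Then
\begin{equation}\label{eq:minor}
J\text{ is tight}\iff\text{the principal minor }\det P_J\text{ is nonzero}.
\end{equation}

\subsection{Wheels}

A pair of tight states $J\subsetneq J'$ with no tight state strictly between them is a \emph{wheel} of size $|J'\setminus J|$. To study one wheel, we freeze the other boxes and regard them as part of $S'$. This merges some regions and reduces us to the case $(J,J')=(\emptyset,E)$.

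\begin{lemma}\label{lem:wheel}
If $(\emptyset,E)$ is a wheel, then the boxes can be numbered by $\Z/c$ so that the positive regions are $H,V_1,\dots,V_c$, with
\[ o_i=H,\qquad a_i=V_i,\qquad b_i=V_{i+1}. \]
One negative region $H'$ contains all entry middles. It contains no exit fringe and is not adjacent to $H$.
\end{lemma}

\begin{proof}
Consider the directed graph with adjacency matrix $P$. It has a cycle, because $\det P\neq0$. If $J$ is the vertex set of a shortest cycle, then $P_J$ is a cyclic permutation matrix. By \eqref{eq:minor} we get $J=E$. So, after renumbering, $\{o_i,b_i\}=\{o_{i+1},a_{i+1}\}$ for all $i$.

Thus $o_i$ is $o_{i+1}$ or $a_{i+1}$. Direct the edges of the tree $G_\emptyset$ from $o_j$ to $a_j$. Then $o_c,o_{c-1},\dots,o_1,o_c$ is a closed walk which either pauses or follows a directed edge. In a tree such a walk is constant. This proves the first claim.

Consider the simple closed curve, the \emph{rim}, that runs through the $V_i$ and along the entry sides of the boxes. The region $H$ is connected and disjoint from the rim, so all exit sides lie on the same side of it. The other side contains just one negative region $H'$, and this region contains the entry middles.
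\end{proof}

We call $H$ the \emph{hub}, and we call the negative regions other than $H'$ \emph{inner}. The lemma has the following consequence, for any holonomies in the boxes:
\begin{equation}\label{eq:once}
\text{a leaf that exits a box stays in $H$ and the inner regions.}
\end{equation}
In particular, it never meets a box again.

For tight states $J\subseteq J'$, let $n(J,J')$ be the charge of the layer between $S_J$ and $S_{J'}$, defined by capping as before. It is additive, and $n(\emptyset,E)=n(S)$.

\begin{lemma}\label{lem:wheelcharge}
A wheel of size $c$ has charge $c-1$. If $c=1$, its two spheres are isotopic through convex spheres, by an isotopy arbitrarily close to the layer between them.
\end{lemma}

\begin{proof}
Suppose first that $c=1$. Then $H$ is a disk which the flow enters through the exit middle and leaves through an arc of $\Gamma$. By (G2) we can remove all singular points from $H$, by an isotopy which is supported away from the box and is the same for both spheres. Now interpolate between the two graphs over the box. By \eqref{eq:once}, no closed leaf or retrograde connection passes through the box. So all these spheres are convex by (G1).

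For general $c$ we express the charge as a linking number. A plane field along a graph over $S$ is a nowhere vanishing pair $(X,u)$ of a vector field and a function. Let $\mathcal A$ be the space of pairs for which $u$ vanishes transversely on a single circle and $X(u)<0$ there. This space is homotopy equivalent to the space of co-oriented circles in $S$, so it is simply connected. The tight layer between two tight convex spheres gives a path in $\mathcal A$, by (G2) and (E). Hence the charge is the difference of Hopf invariants between the path defined by our layer and any path in $\mathcal A$ with the same ends. Along the first path, the zeros of $X$ and their signs are constant.

Choose a point of $\Gamma\cap\partial H$ away from the boxes. Near it, create a canceling pair of zeros of $X$ on each side of $\Gamma$, for the whole path at once. Remove a small disk that straddles $\Gamma$ and contains just the two new zeros of index $+1$. Call the complement $D$.

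At each end of the path, the disks $R_\pm\cap D$ contain zeros of total index $0$. Cancel them inside these disks, which extends the path within $\mathcal A$. The two new ends can be joined in $\mathcal A$ by a path that is constant outside $D$ and has no zeros in $D$. The positive and negative zeros now trace closed links $L_+$ and $L_-$ in $D\times[0,1]$. These are the preimages of the two poles under the Gauss map, so the charge is $\operatorname{lk}(L_+,L_-)$ up to a universal sign.

Project to $D$. The top part of $L_+$ becomes a $1$-chain $T$ in the set $R_+$ of $S_E$. The bottom part of $L_-$ becomes a $1$-chain $T'$ in the set $R_-$ of $S_\emptyset$. Every crossing of $L_+$ over $L_-$ is a point of $T\cap T'$. Such points lie in the boxes. By Lemma \ref{lem:boxes}(b), the two relevant bands cross once in each box, with the same sign in all boxes.

It remains to find the multiplicities of $T$ and $T'$ along these bands. The $i$-th positive band cuts off $V_{i+1}$, whose zeros have total index $1$. So $T$ crosses every band with multiplicity one. Each negative band cuts off one inner region. Its zeros in $D$ have total index $1$, except for the one region that meets the removed disk, where the total is $0$. So $T'$ crosses $c-1$ of the bands with multiplicity one, and the last with multiplicity zero. The directions are the same in all boxes. Hence the charge is $\varepsilon(c-1)$ for a universal sign $\varepsilon$.

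To fix the sign, note that the proof of Theorem \ref{thm:main}(i) below works for either value of $\varepsilon$, with $n(\xi)$ replaced by $\varepsilon n(\xi)$. If $\varepsilon=-1$, it would give the complete $h$-principle on $\NS^3$ for $d_3=\frac12$. This contradicts \cite{Vogel}, so $\varepsilon=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charge}]
A maximal chain of tight states from $\emptyset$ to $E$ consists of $r$ wheels. By Lemma \ref{lem:wheelcharge},
\begin{equation}\label{eq:chain}
n(S)=c-r.
\end{equation}
Suppose that $r=c$, which includes the case $c=0$. Then $S_\emptyset$ and $S_E$ are isotopic through convex spheres. Cap a lower push-off of $S_\emptyset$ with a tight ball. By (G2), an upper push-off of $S_E$ also bounds a tight ball, and this ball contains $S$. So if $S$ is overtwisted, then $1\leq r\leq c-1$.
\end{proof}

The next lemma is needed only for the failure of the $h$-principle.

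\begin{lemma}\label{lem:even}
If $n(S)=c-2$, then the number of tight states is even.
\end{lemma}

\begin{proof}
By \eqref{eq:minor}, this number is congruent to $\sum_J\det P_J=\det(P+I)$ modulo $2$. The rows of $P+I$ represent the vectors $a_i+b_i$. So it is enough to find a positive region that is none of the $a_i$ or $b_i$. Call such a region \emph{free}.

By \eqref{eq:chain} there is a tight state $J$ such that $(\emptyset,J)$ and $(J,E)$ are wheels. Put $L=E\setminus J$. The hub $H_J$ of the first wheel is a component of the tree $G_J$ with its $J$-edges removed. It contains every $o_j$ and no $a_j$ or $b_j$, for $j\in J$. The hub $H_L$ of the second wheel is described in the same way, using $L$. A common vertex of the two hubs is free, so assume that they are disjoint.

Every $L$-edge has an end in $H_L$, so $H_J$ contains no edge. Hence $H_J$ is a single vertex, and so is $H_L$. They are not adjacent, since an edge joining them would lie in one of the hubs. Thus $G_J$ consists of two stars, centered at $H_J$ and $H_L$, with one common leaf $v$. If neither center is free, then $H_J=b_l$ for some $l\in L$, and $H_L=a_j$ for some $j\in J$.

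Consider the simple closed curve that goes from $o_l=H_L$ through $B_l$ to $b_l=H_J=o_j$, and returns through $B_j$ to $a_j=H_L$. The three regions at a box appear in the same cyclic order for all boxes. Therefore $a_l$ and $b_j$ lie on opposite sides of this curve. On the other hand, the rim of the second wheel joins $a_l$ to $v$ through leaves of the $L$-star and boxes other than $B_l$. The rim of the first wheel joins $b_j$ to $v$ through leaves of the $J$-star and boxes other than $B_j$. Both paths avoid the curve, which is a contradiction.
\end{proof}

\section{The $h$-principle on $M_g$}\label{sec:generic}

In this Section we prove all of Theorem \ref{thm:main} except the non-injectivity. The group $H_2(M_g)$ is generated by embedded spheres. So $\xi$ is strongly overtwisted if $e(\xi)\neq0$, and Theorem \ref{thm:general} applies. From now on $e(\xi)=0$.

\subsection{Sweepouts}

Fix a Morse function $f$ on $M_g$ with distinct critical values, whose regular levels are unions of spheres. Let $A$ be its set of saddles, which we take to be empty for $g=0$. Near $p\in A$ choose cylindrical coordinates with $f=f(p)\pm(z^2-r^2)$. After an isotopy, $\xi=\ker(dz+r^2d\theta)$ near $p$. We work in $\C(M_g;\xi,\rel A)$.

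Given a compact family, choose $\delta$ so that all its members are standard near $\Omega_p=\{|z|\leq\delta,\ r\leq2\delta\}$. For $|t-f(p)|\leq\delta^2/2$, the components of $f^{-1}(t)$ that meet $\Omega_p$ leave two disks $D_t^\pm$ outside it. These disks have transverse boundary. Close them up by rotationally symmetric caps in $\Omega_p$. This gives two product families of spheres $S_t^\pm$, which we choose to agree with the level spheres at the two-sheeted end of the interval.

\begin{lemma}\label{lem:saddle}
If $D_t^+$ and $D_t^-$ are tight, then $D_t^+\cup\Omega_p\cup D_t^-$ is tight.
\end{lemma}

\begin{proof}
Thicken the disks to tight balls $\bigcup_{|s-t|\leq\epsilon}D_s^\pm$. Since $e(\xi)=0$, the two faces of each ball have self-linking number $-1$. By (E) we can make their foliations standard. By (E) again, each ball is then contactomorphic, relative to its intersection with $\Omega_p$, to a ball bounded by surfaces of revolution in $(\R^3,\ker(dz+r^2d\theta))$. So the union embeds in this tight manifold.
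\end{proof}

The \emph{sweepout} consists of the level spheres of $f$, with one change. Near each saddle we use the spheres $S_t^\pm$, up to a switching value on the one-sheeted side. The spheres of the sweepout are pairwise disjoint. By Lemma \ref{lem:saddle}, a level of $f$ is overtwisted if and only if one of the corresponding spheres is. When only finitely many levels are overtwisted, we choose the switching values among the tight levels.

\begin{proposition}\label{prop:decomp}
Suppose that all spheres of the sweepout have finitely many singular points for a contact structure $\eta$. Then $\eta\notin\U_\infty$ if and only if only finitely many of them, $S^1,\dots,S^r$, are overtwisted. In that case $\eta\notin\U_{r+1}$, the $S^j$ have tight sides, and
\[ n(\eta)=n(S^1)+\dots+n(S^r). \]
If $r=0$, then $\eta$ is tight.
\end{proposition}

\begin{proof}
Infinitely many overtwisted levels give infinitely many disjoint overtwisted slabs. Conversely, a compact union of tight levels, or of tight spheres in a product family, can be cut into tight pieces along finitely many spheres. We can perturb these spheres to be convex, so the union is tight by (C). Hence every overtwisted slab contains an overtwisted level, and the $S^j$ have tight sides.

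Replace a thin neighborhood $N_j$ of each $S^j$ by a tight $\NS^2\times[0,1]$. The new structure is tight by the same cutting argument, with Lemma \ref{lem:saddle} used at the switching values. So it is $\xi_{\std}$, and $\eta$ is its connected sum with the $\widehat N_j$.
\end{proof}

\subsection{Generic families}

A \emph{connection} is a leaf that starts at a negative singular point or a nondegenerate saddle, and ends at a positive singular point or a nondegenerate saddle. The multiplicity $\mu$ of a singular point is $1$ if it is nondegenerate. Otherwise it is the order of vanishing of $X$ along a center manifold. Put
\[ \cod(S)=\#\{\text{connections}\}+\sum(\mu-1), \]
where the sum is over the singular points. If $S$ has $c$ retrograde connections, we say that it has $\cod(S)-c$ \emph{defects}. Its \emph{weight} is $\max(\cod(S)-1,0)$. For a family $\xi_k$, let $w(k)$ be the total weight of the spheres of the sweepout.

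Suppose that $S$ has no defects for $\xi_{k_0}$. By (G3), each of its retrograde connections persists for nearby $k$ on exactly one nearby sphere, at a value $t=\tau_i(k)$ that depends smoothly on $k$.

\begin{lemma}\label{lem:generic}
A family $\xi_k$, parametrized by a compact $d$-manifold $K$, has arbitrarily small perturbations with the following properties.
\begin{itemize}
\item[(a)] All spheres have finitely many singular points, and $w\leq d$. The set $\{w\geq j\}$ is covered by the images of countably many manifolds of dimension at most $d-j$.
\item[(b)] For any finite set of spheres without defects, the differences $\tau_i-\tau_{1}$ within each sphere together define a submersion.
\end{itemize}
If $K$ is a cube, we may require the same on its faces. It then also holds on the faces of almost every subdivision by coordinate hyperplanes.
\end{lemma}

\begin{proof}
This is the Kupka--Smale argument. The contact condition is open, so we may perturb the foliations freely outside the $\Omega_p$. Near the extrema and inside the $\Omega_p$, all singular points are nondegenerate and elliptic. The linearization at any singular point has corank at most one. So, by jet transversality, multiplicity $\mu$ is a condition of codimension $\mu-1$ on $(k,t)$.

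Each end of a connection lies on a local center-stable or center-unstable curve of a singular point. For any finite $r$, such a curve can be chosen to depend in a $C^r$ way on $(k,t)$. It contains every half-leaf that stays near the singular point, also for nearby parameters. So every connection solves one of countably many $C^r$ equations in $(k,t)$, each saying that two such curves lie on the same leaf. A perturbation in a small box on a connection changes its equation. It changes neither the equations of the other connections nor the jets at singular points.

By the Sard--Smale theorem, all finite systems of these conditions on disjoint spheres are generically cut out transversely. Each sphere involved adds one variable $t$. This gives (a) and (b). The statement on subdivisions follows from Sard's theorem.
\end{proof}

We call such families \emph{generic}. For a generic family put $Z=\{k:\xi_k\notin\U_\infty\}$. Let $k\in Z$, and suppose that the overtwisted spheres $S^1,\dots,S^r$ have $c_1,\dots,c_r$ retrograde connections. Theorem \ref{thm:charge} and Proposition \ref{prop:decomp} give
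\begin{equation}\label{eq:key}
r\ \leq\ n(\xi)=\sum_j n(S^j)\ \leq\ \sum_j(c_j-1)\ \leq\ w(k)\ \leq\ d .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}, except non-injectivity]
Since $\xi$ is overtwisted, we have $r\geq1$ in \eqref{eq:key}. So $Z$ is empty unless $1\leq n(\xi)\leq d$. Therefore $\xi$ is persistently overtwisted if $n(\xi)\leq0$, and it is $(n-1)$-persistently overtwisted if $n=n(\xi)\geq1$. Now apply Theorem \ref{thm:general}.
\end{proof}

\section{Exotic spheres of contact structures}\label{sec:exotic}

In this Section $n=n(\xi)\geq1$. For a generic family, \eqref{eq:key} and Proposition \ref{prop:decomp} show that $Z=\{k:\xi_k\notin\U_{n+1}\}$. In particular, $Z$ is closed. The main step is the following.

\begin{proposition}\label{prop:cycle}
For a generic family over $K=[0,1]^{n+1}$, the set $Z\cap\partial K$ is finite and has even cardinality.
\end{proposition}

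Let $k_0\in Z$. For $k$ near $k_0$, the spheres outside thin layers around the overtwisted spheres of $\xi_{k_0}$ remain tight. So we can describe $Z$ near $k_0$ one layer at a time. We say that a layer is \emph{good} for $k$ if it contains only finitely many overtwisted spheres. Thus $k\in Z$ if and only if all layers are good.

\subsection{Spheres without defects}

\begin{lemma}\label{lem:nodefect}
Let $S$ be an overtwisted sphere of $\xi_{k_0}$ without defects. Its layer is good for a nearby $k$ if and only if the state $\{i:\tau_i(k)<t\}$ is tight for every $t$.
\end{lemma}

\begin{proof}
The saddle separatrices other than the $\gamma_i$ come from sources or go to sinks. So, if the boxes are thin, no leaf of a nearby foliation meets the boxes twice. For $t\neq\tau_i(k)$ there is then no closed leaf or retrograde connection, and the sphere is convex. By (G3), the incoming separatrix in $B_i$ comes from the region $b_i$ if $\tau_i(k)<t$, and from $a_i$ otherwise. So the positive graph is homotopy equivalent to $G_J$ for $J=\{i:\tau_i(k)<t\}$. The claim follows from (G1) and (G2).
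\end{proof}

Consider a generic family of dimension $n$. At a point of $Z$, all inequalities in \eqref{eq:key} except possibly the first are equalities. So every overtwisted sphere is a wheel without defects, and all other spheres have weight $0$. By Lemma \ref{lem:nodefect}, $Z$ is given locally by the equality of the $\tau_i$ within each wheel. By Lemma \ref{lem:generic}(b), their $n$ differences are local coordinates. Hence $Z$ is finite. We call its points \emph{regular}.

\subsection{Wheels with a defect}

Let $S$ be an overtwisted sphere of $\xi_{k_0}$ with $n(S)=c-1$ and at most one defect. By \eqref{eq:chain}, $(\emptyset,E)$ is a wheel, and we use the notation of Lemma \ref{lem:wheel}. Let $\gamma_i$ run from $q_i$ to $p_i$.

Call $p_i$ \emph{clean} if it is nondegenerate and its outgoing leaves do not end at positive singular points. Call $q_i$ \emph{clean} if it is nondegenerate and its incoming leaves do not start at negative singular points. One defect cannot spoil points of both signs. Reversing the co-orientation of $\xi$ if necessary, we assume that every $p_i$ is clean.

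Choose a thin layer $t_-\leq t\leq t_+$ around $S$ with convex ends, and let $k$ be close to $k_0$. The function $u$ still solves \eqref{eq:div} on $S'$, and \eqref{eq:once} still holds. There are no closed leaves, because the regions are disks on which the divergence can be given a fixed sign.

Since $p_i$ is clean, exactly one leaf $e_i$ through $B_i$ converges to a positive singular point. Followed backwards, $e_i$ enters $H'$. Either it is a retrograde connection, or it goes on to enter some $V_l$ and stays there. In the second case we call $l\in\Z/c$ the \emph{label} of $e_i$. Labels are locally constant in $(k,t)$. For fixed $k$ they are defined for all but countably many $t$. Indeed, only finitely many spheres have positive weight, and the other retrograde values of $t$ are isolated by (G3).

When all labels are defined, the sphere is convex. Its positive graph is connected if and only if the labels are distinct. Let $N_v(k,t)$ be the number of leaves $e_i$ with label $v$. Then
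\begin{equation}\label{eq:good}
\text{the layer is good}\iff N_v(k,t)=1\text{ for all $v$ and almost all $t$}.
\end{equation}
For the implication from right to left, note that a sphere of weight $0$ is either convex and tight, or has a single retrograde connection and tight sides. In the second case it is tight by Theorem \ref{thm:charge}.

As $t$ increases, the label of $e_i$ moves monotonically through the list
\begin{equation}\label{eq:order}
i,\ i-1,\ i-2,\ \dots,\ i+1-c,
\end{equation}
possibly skipping entries. To see this, note that the leaves crossing the disk $H'$ are disjoint. So \eqref{eq:order} is the order in which the labels occur along the entry middle of $B_i$, from bottom to top. If $w(k)=0$, monotonicity follows from (G3). Such $k$ are dense and labels are locally constant, so it holds for every $k$. If $q_i$ is clean, only the labels $i$ and $i+1$ occur, and the switch takes place at a value $\tau_i(k)$ in the interior of the layer.

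For $\lambda\in\R$ define
\[ Y_v(k)=\int_{t_-}^{t_+}\big(1-N_v(k,t)\big)\,e^{\lambda t}\,dt,\qquad v\in\Z/c. \]
These functions are continuous and their sum is zero. They define a map $Y$ to $\R^{c-1}$, which vanishes when the layer is good.

\begin{lemma}\label{lem:Y}
If $Y(k)=0$, then the spheres of the layer have total weight at least $c-1$.
\end{lemma}

\begin{proof}
Suppose first that, for this $k$, all but one of the $e_i$ take only the labels $i$ and $i+1$. We may assume that the exception is $e_c$, and we write the labels as $1,\dots,c$. For $v<c$, let $\tau_v$ be the value at which $e_v$ switches. Let $\theta_v$ be the value from which on the label of $e_c$ is at most $v$. The number of labels that are at most $v$ is
\[ v-1+\mathbf 1_{t<\tau_v}+\mathbf 1_{t>\theta_v}. \]
Hence $Y_1+\dots+Y_v=\int_{\tau_v}^{\theta_v}e^{\lambda t}dt$. So $Y(k)=0$ forces $\tau_v=\theta_v$ for all $v$, and the layer is good by \eqref{eq:good}. Its charge is still $c-1$, so its weight is at least $c-1$ by Theorem \ref{thm:charge}.

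The assumption of the previous paragraph holds if $c=2$, or if at most one $q_i$ fails to be clean. A saddle-node has only one outgoing leaf. So the only remaining case is that $c\geq3$, one saddle $q$ emits two of the $\gamma_i$, and the defect is a connection from another negative saddle $q'$ to $q$.

The second incoming leaf of $q$ gives the two connections a common adjacent label. So we may number them $\gamma_0$ and $\gamma_1$, with common label $1$. The two incoming leaves of $q'$ then come from $V_0$ and $V_2$. When the defect is broken, the corresponding incoming leaf $\ell$ of $q$ also comes from $V_0$ or from $V_2$. The leaf $e_0$ runs through some of the labels $0,2,1$, and it has label $2$ only when $\ell$ comes from $V_2$. The leaf $e_1$ runs through some of $1,0,2$, and it has label $0$ only when $\ell$ comes from $V_0$.

By the first paragraph, we may assume that both of these extra labels occur. No other leaf has label $1$. So $Y_1=0$ says that $e_0$ leaves the label $2$ at the same value $t^*$ at which $e_1$ enters the label $0$. At $t^*$ both leaves are retrograde connections and the defect is present, so this sphere has $\cod\geq3$. The equations $Y_3=\dots=Y_{c-1}=0$ give $\tau_2=\dots=\tau_{c-1}$, which is a sphere with $c-2$ further connections. The total weight is at least $2+(c-3)=c-1$.
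\end{proof}

\subsection{Proof of the failure of the $h$-principle}

\begin{proof}[Proof of Proposition \ref{prop:cycle}]
Subdivide $K$ into small boxes $Q$ by generic coordinate hyperplanes. Then $Z$ misses the $(n-1)$-faces and meets the $n$-faces in finitely many regular points. Each interior $n$-face belongs to two boxes. So it is enough to show that $|Z\cap\partial Q|$ is even when $Q$ lies in a small neighborhood of a point $k_0\in Z$. By \eqref{eq:key} with $d=n+1$, there are two cases.

\emph{Case 1: one overtwisted sphere has charge $c-2$.} Then the others are wheels, and none of them has a defect. The differences of the $\tau_i$ are coordinates near $k_0$. By \eqref{eq:chain}, a chain of tight states of the exceptional sphere has at most two steps. So, by Lemma \ref{lem:nodefect}, $Z$ is a union of rays from $k_0$, one for each tight state $J\neq\emptyset,E$. The number of rays is even by Lemma \ref{lem:even}. They are transverse to $\partial Q$, so $|Z\cap\partial Q|$ is even.

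\emph{Case 2: all overtwisted spheres are wheels, with at most one defect in total.} Combine the maps $Y$ of the layers into one continuous map $Y:\partial Q\to\R^n$. It vanishes on $Z$. By Lemma \ref{lem:Y}, all its zeros lie in the set $\{w\geq n\}\cap\partial Q$, which is countable and does not depend on $\lambda$. At a point of this set outside $Z$, some $1-N_v$ is not almost everywhere zero. Then $Y_v$ is a nonzero analytic function of $\lambda$. So we can choose $\lambda$ with $Y^{-1}(0)=Z\cap\partial Q$.

Near a zero, which is a regular point, the labels change at finitely many values $\tau_i$ that depend smoothly on $k$. A connection that is alone on its sphere does not change any label, since the labels are distinct before and after it. Hence $Y$ is a linear function of the $n$ quantities $\int_{\tau_1}^{\tau_i}e^{\lambda t}dt$, taken within the wheels. These quantities are local coordinates. The zero is isolated, so the linear function is invertible and the local degree is $\pm1$. The local degrees of a map from an $n$-sphere to $\R^n$ add up to zero. So the number of zeros is even.
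\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Put $c=n+1$. Consider the following foliation of a sphere $S$, with indices in $\Z/c$. It has sources $h,v_i$, sinks $h',v_i'$, negative saddles $q_i$ and positive saddles $p_i$. The saddle $q_i$ receives leaves from $v_i$ and $v_{i+1}$, and sends leaves to $h'$ and $p_i$. The saddle $p_i$ receives leaves from $h$ and $q_i$, and sends leaves to $v_i'$ and $v_{i+1}'$. Thus the $v_i$ and $q_i$ lie on a circle, with $h'$ outside and the other points inside.

This foliation determines a contact germ. By (G3), the nearby parallel spheres are convex and their positive graphs are stars. So $S$ has tight sides. It is a wheel without defects, of charge $n$.

Insert a neighborhood of $S$ into $(M_g,\xi_{\std})$ so that $S$ is a level sphere near a minimum of $f$, with tight complement. By Theorem \ref{thm:E}, the resulting structure is isotopic to $\xi$. Small changes in the boxes extend it to a family $F$ over $\D^n$ in which the differences of the $\tau_i$ are coordinates. By Lemma \ref{lem:nodefect}, exactly one member of $F$ lies outside $\U_\infty$. The same is true for all small perturbations of $F$.

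By Proposition \ref{prop:patch}, there is a family $F'$ in $\U_{n+1}$ with the same boundary which is formally homotopic to $F$ relative to the boundary. So $F\cup F'$ is a formally trivial $n$-sphere in $\C(M_g;\xi,\rel A)$. Suppose that it extends over $K=[0,1]^{n+1}$. After a small generic perturbation, $Z\cap\partial K$ is a single point. This contradicts Proposition \ref{prop:cycle}.

So the group \eqref{eq:relA} is nonzero for $j=n+1$. Since $i_{\C}$ is surjective on $\pi_{n+1}$, it is not injective on $\pi_n$.
\end{proof}

\section{Applications}\label{sec:applications}

In this Section we prove the corollaries. Let $\Phi$ be the homotopy fiber of $i_{\C}$. In case (i) of Theorem \ref{thm:main} it is weakly contractible. In case (ii) it is $(n-1)$-connected and $\pi_n\Phi\neq0$.

\subsection{Proof of Corollary \ref{cor:cont}}

It is enough to show that both maps have homotopy fiber $\Omega\Phi$.

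Consider the diffeomorphisms that preserve the homotopy class of $\xi$. By Theorem \ref{thm:E} they also preserve its isotopy class. They fiber over $\C(M_g;\xi)$ with fiber $\Cont(M_g,\xi)$. The corresponding formal diffeomorphisms fiber over $\FC(M_g;\xi)$ with fiber $\FCont(M_g,\xi)$; see \cite[\S2]{F}. The two total spaces are equivalent, which proves the claim for the first map.

Next consider the space of pairs formed by a structure in $\C(M_g;\xi)$ and an overtwisted disk for it, together with the analogous space for plane fields. Both fiber over the space of germs of smooth embeddings of the disk. By Theorem \ref{thm:E} they are weakly equivalent. Their homotopy fibers over $\C(M_g;\xi)$ and $\FC(M_g;\xi)$ are $\EmbOT(M_g,\xi)$ and $\CFr(M_g,\xi)$. This proves the claim for the second map. \qed

\subsection{Proof of Corollary \ref{cor:sphere}}

The Gauss map identifies plane fields with maps $\NS^3\to\NS^2$, which gives the first claim. The group $\Cont(\NS^3,\xi)$ fibers over $\CFr(\NS^3,\xi)\simeq\NS^3\times\NS^1$. The fiber is equivalent to the contactomorphism group of the complement of a Darboux ball. The diffeomorphism group of this complement is contractible \cite{Hatcher}, so the fiber is the loop space of its space of contact structures. By \eqref{eq:relA} and Theorem \ref{thm:main}, that space is a component of $\Omega^3\NS^2$. \qed

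\subsection{Proof of Corollary \ref{cor:disks}}

The space $\CFr(M_g,\xi)$ is connected. So Corollary \ref{cor:cont} gives connectedness in all cases except $n=1$.

Let $n=1$, and fix two disjoint overtwisted disks $\Delta$ and $\Delta'$. Run the proof of Corollary \ref{cor:cont} relative to $\Delta$, where Theorem \ref{thm:E} applies. It shows that $\EmbOT(M_g\setminus\Delta,\xi)\to\CFr(M_g\setminus\Delta,\xi)$ is a weak equivalence. Every loop of frames can be moved off $\Delta$. Hence $\EmbOT(M_g,\xi)\to\CFr(M_g,\xi)$ is surjective on $\pi_1$ based at $\Delta'$. Its homotopy fiber $\Omega\Phi$ is disconnected, so $\EmbOT(M_g,\xi)$ is disconnected. \qed

\begin{thebibliography}{99}

\bibitem{BEM} M.~S. Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.

\bibitem{Colin} V.~Colin, \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris S\'er. I 324 (1997), 659--663.

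\bibitem{E89} Y.~Eliashberg, \emph{Classification of overtwisted contact structures on $3$-manifolds}, Invent. Math. 98 (1989), 623--637.

\bibitem{E92} Y.~Eliashberg, \emph{Contact $3$-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier 42 (1992), 165--192.

\bibitem{EN} J.~Etnyre and L.~Ng, \emph{Problems in low dimensional contact topology}, Proc. Sympos. Pure Math. 71 (2003), 337--357.

\bibitem{FFPS} D.~Farias, E.~Fern\'andez, F.~Presas and G.~S\'anchez-Arellano, \emph{Convex disks with Legendrian boundary in overtwisted contact $3$-manifolds}, arXiv:2501.09232.

\bibitem{F} E.~Fern\'andez, \emph{Strongly overtwisted contact $3$-manifolds}, arXiv:2402.08204.

\bibitem{G91} E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991), 637--677.

\bibitem{G00} E.~Giroux, \emph{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. 141 (2000), 615--689.

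\bibitem{G01} E.~Giroux, \emph{Structures de contact sur les vari\'et\'es fibr\'ees en cercles au-dessus d'une surface}, Comment. Math. Helv. 76 (2001), 218--262.

\bibitem{Gompf} R.~Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998), 619--693.

\bibitem{Hatcher} A.~Hatcher, \emph{A proof of the Smale conjecture}, Ann. of Math. 117 (1983), 553--607.

\bibitem{Honda} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000), 309--368.

\bibitem{HKM} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Pinwheels and bypasses}, Algebr. Geom. Topol. 5 (2005), 769--784.

\bibitem{Huang} Y.~Huang, \emph{Bypass attachments and homotopy classes of $2$-plane fields in contact topology}, arXiv:1105.2348.

\bibitem{KM} T.~K\'alm\'an and D.~Mathews, \emph{Tight contact structures on Seifert surface complements}, arXiv:1709.10304.

\bibitem{Taylor} J.~Taylor, \emph{Relative $h$-principle and contact geometry}, arXiv:2210.03185.

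\bibitem{Vogel} T.~Vogel, \emph{Non-loose unknots, overtwisted discs, and the contact mapping class group of $S^3$}, Geom. Funct. Anal. 28 (2018), 228--288.

\end{thebibliography}

\end{document}
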